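\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathrm{B}}
\newcommand\GL{\mathrm{GL}}
\newcommand\sA{\mathcal{A}}
\newcommand\sB{\mathcal{B}}
\newcommand\sE{\mathcal{E}}
\newcommand\sF{\mathcal{F}}
\newcommand\sG{\mathcal{G}}
\newcommand\sI{\mathcal{I}}
\newcommand\sJ{\mathcal{J}}
\newcommand\sL{\mathcal{L}}
\newcommand\sM{\mathcal{M}}
\newcommand\sN{\mathcal{N}}
\newcommand\sR{\mathcal{R}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Aut{Aut}
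\DeclareMathOperator\Out{Out}

\begin{document}
\title{Approximating higher classifying spaces\\ by smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Riemann existence theorem to the higher homotopy groups: a
fibration over a quasi-projective complex variety whose fibres have finite
homotopy groups is, in any given range of degrees, the fibration underlying a
smooth morphism of varieties. We deduce that a simply connected homotopy $d$-type
of finite type belongs to a smooth affine variety as soon as it is rationally
that of a simply connected smooth variety. In particular the Eilenberg--MacLane
spaces of finitely generated abelian groups and the classifying spaces of
connected finite loop spaces have algebraic approximations. We also show that a
topological $K$-theory class with an algebraic multiple becomes algebraic after
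pullback by an arbitrarily highly connected morphism.
\end{abstract}

A finite covering space of a complex variety is again a variety; this is the
Riemann existence theorem. One degree higher, a finite group $G$ acts freely on
highly connected smooth varieties, and the quotients approximate $\B G=K(G,1)$.
By the work of Godeaux, Serre \cite{Se} and Atiyah and Hirzebruch \cite{AH} they
can be made projective at the cost of a factor $\C P^\infty$. Ekedahl \cite{Ek}
extended the projective construction, in cohomological form, to reductive
groups, and the open approximations underlie Totaro's Chow ring of $\B G$
\cite{To2}. These varieties are the usual means of showing that a torsion
phenomenon of topology occurs in algebraic geometry. However, they all come from
a group acting on a variety, and this method says nothing about the next space
in line, $K(\Z/p,2)$.

We shall show that there is no such limitation, and this over an arbitrary base.
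Let $Z\to X$ be a fibration over a quasi-projective variety whose fibres have
finitely many components and finitely many non-trivial homotopy groups, all
finite. Our main result, Theorem~\ref{main}, gives for every $n$ a smooth
morphism $Y\to X$ with $Y$ affine and a map $Y\to Z$ over $X$ that is
$n$-connected on each fibre. The monodromy and the $k$-invariants are arbitrary.

This removes all torsion from the question of which simply connected homotopy
types occur, in a given range, for smooth varieties. Morgan \cite{Mo} found that
there are restrictions on their rational homotopy types. We prove in
Theorem~\ref{rational} that every restriction is a rational one. For instance, if
a simply connected finite complex is rationally equivalent to a simply connected
smooth variety, then its wedge with some spheres of any given large dimension is
homotopy equivalent to a smooth affine variety. Recently Guo, Kusakabe and Wang
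\cite{GKW} realised all finite complexes by Oka manifolds and asked about the
algebraic analogue (Problem~5.13 there); their algebraic approximations are those
of $K(G,1)$. A second application, Theorem~\ref{Ktheory}, implies that every
counterexample to the integral Hodge conjecture on a threefold becomes algebraic
on a variety having the same homotopy type in as large a range as one wishes.

The proof has two parts. In the first we lower the degree of an
Eilenberg--MacLane fibre by one. In exchange the base is multiplied by an affine
space and the coefficients become a constructible sheaf, whose monodromy is
chosen so as to kill all the unwanted homology. This is in the spirit of the
Kan--Thurston theorem \cite{KT}, and the way we use the multiplicative group of a
large finite field comes from Quillen \cite[\S11]{Qu}. What remains is a gerbe
whose band jumps along subvarieties. In the second part we approximate it stratum
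by stratum and join the pieces by a dilatation (cf.\ \cite[\S3.2]{BLR} and, for
the use of such modifications in topology, \cite{KZ}). Our varieties are affine,
and the corresponding problem for projective varieties is not settled here.

\section{The approximation}

A \emph{variety} is a separated scheme of finite type over $\C$, and topological
terms refer to its space of complex points. A map is \emph{$n$-connected} if its
homotopy fibres are $(n-1)$-connected; we always take $n\ge1$. A space is
\emph{$\pi$-finite} if it has finitely many components and its homotopy groups
are finite and vanish from some degree on. Constructible sheaves are
algebraically constructible and have finite stalks, so that their \'etale and
classical cohomology agree \cite[XVI, 4.1]{SGA4}.

It is convenient to use sheaves of spaces, in the homotopical sense, for the
classical topology. A map of such sheaves is $n$-connected if it is so on every
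stalk. We recall the following facts (see \cite[App.~A]{Lu} and \cite[\S\S3,
6]{Vo}).
\begin{itemize}
\item Fibrations over $X$ correspond, by taking local sections, to locally
constant sheaves. The stalks are the fibres.

\item If $f\colon Y\to X$ is smooth, then $f^*$ has a left adjoint $f_\sharp$. It
commutes with base change and satisfies the projection formula
$f_\sharp(\sE\times_{f^*\sB}f^*\sA)\simeq f_\sharp\sE\times_\sB\sA$.

\item For any $X$ the constant sheaf functor has a left adjoint $\Pi(X,-)$, which
takes a locally constant sheaf to the total space of its fibration. By base
change $(f_\sharp\sE)_x=\Pi(Y_x,\sE)$. In particular $f_\sharp*$ has stalks
$Y_x$. The functors $f_\sharp$ and $\Pi$ preserve $n$-connected maps, because
their right adjoints preserve truncated maps.

\item If $f$ is smooth of relative dimension $e$, then on the complexes of chains
we have $C_*(f_\sharp\sE)\simeq Rf_!C_*(\sE)[2e]$.
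\end{itemize}

An \emph{$n$-model} of a sheaf $\sE$ on $X$ consists of an affine variety $Y$, a
smooth morphism $f\colon Y\to X$ and a section $s$ of $f^*\sE$, such that the
induced map $Y_x\to\sE_x$ is $n$-connected for every $x\in X$. Equivalently,
$f_\sharp*\to\sE$ is $n$-connected. Models may be composed in two ways.
\begin{itemize}
\item[(a)] If $f\colon Y\to X$ is smooth and $f_\sharp\sE'\to\sE$ is
$n$-connected, then an $n$-model of $\sE'$ is an $n$-model of $\sE$.

\item[(b)] Let $\sE\to\sB$ be a map, $(Y,s)$ an $n$-model of $\sB$, and $\sE'$
the fibre of $f^*\sE\to f^*\sB$ over $s$. Then an $n$-model of $\sE'$ is an
$n$-model of $\sE$.
\end{itemize}
Here (a) holds as $f_\sharp$ preserves $n$-connected maps, and (b) follows from it
since $f_\sharp\sE'\simeq(f_\sharp*)\times_\sB\sE$.

Fix a prime $p$ and an integer $n$. We consider functors $\Phi$ from finite
dimensional $\F_p$-vector spaces to themselves with $\Phi(0)=0$. Recall from
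\cite{EM} that the $j$th cross effect $\Phi(V_1|\dots|V_j)$ is the natural
direct summand of $\Phi(V_1\oplus\dots\oplus V_j)$ killed by the $j$ projections
that omit one of the $V_i$. We call $\Phi$ \emph{small} if its $(n+1)$st cross
effect vanishes. Subquotients of small functors are small, and so is
$\Phi(V\otimes-)$ if $\Phi$ is. For $k\ge1$ and $1\le b\le n$ the functor
$V\mapsto H_b(K(V,k),\F_p)$ is small, as a smash product of $n+1$ connected
spaces has no reduced homology in degrees $\le n$. Functors are applied to
constructible sheaves sectionwise, followed by sheafification.

\begin{lemma}\label{monodromy}
Let $\Gamma=\pi_1(\A^1\setminus\{0,1\})$.

\textup{(i)} There is a finite $\F_p[\Gamma]$-module $N$ with a non-zero
invariant vector such that the coinvariants $\Phi(N)_\Gamma$ vanish for every
small $\Phi$.

\textup{(ii)} For each $r\ge0$ there is a constructible $\F_p$-sheaf $\sM_r$ on
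$\A^r$ containing the constant sheaf $\F_p$ such that
$H^i_c(\A^r,\Phi(\sM_r))=0$ for $i>r$ and every small $\Phi$.
\end{lemma}

\begin{proof}
Let $q=p^{n+1}$, let $\zeta$ generate $\F_q^\times$ and let
$\theta\colon\F_q\to\F_p$ be a non-zero linear form. We let free generators
$\gamma,\delta$ of $\Gamma$ act on $N=\F_pe\oplus\F_q$ by
\[
\gamma e=\delta e=e,\qquad \gamma w=\zeta w,\qquad \delta w=w+\theta(w)e
\qquad(w\in\F_q).
\]
The eigenvalues of $\gamma$ on the $i$th tensor power of $\F_q$ over $\F_p$ have
the form $\zeta^c$ with $c$ a sum of $i$ powers of $p$. By carrying, and using
$p^{n+1}\equiv1$, we find that $c$ is congruent modulo $q-1$ to a number with
$n+1$ digits in base $p$ and digit sum between $1$ and $i$. For $1\le i\le n$ such
a number lies strictly between $0$ and $q-1$, so $\zeta^c\ne1$. Hence, for
$1\le j\le n$, the space $(N^{\otimes j})_\Gamma$ is spanned by $e^{\otimes j}$.
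But $e^{\otimes j}=(\delta-1)(w\otimes e^{\otimes j-1})$ if $\theta(w)=1$. Thus
$(N^{\otimes j})_\Gamma=0$.

Now let $\Phi$ be small, and let $\Phi'$ be the sum of all subfunctors whose value
on $N$ has zero coinvariants. Then $\Phi'(N)_\Gamma=0$. Suppose that
$\Psi=\Phi/\Phi'$ is non-zero and let its last non-zero cross effect be the
$j$th, so that $1\le j\le n$. This cross effect is additive in each variable and
hence equal to $C\otimes V_1\otimes\dots\otimes V_j$ for some $C\ne0$. The
addition map $V^j\to V$ gives a natural transformation
$C\otimes V^{\otimes j}\to\Psi(V)$. It is non-zero, since for
$V=V_1\oplus\dots\oplus V_j$ it restricts to the inclusion of the cross effect.
As coinvariants are right exact, the inverse image in $\Phi$ of its image
contradicts the maximality of $\Phi'$. This proves (i).

For (ii) let $\sN$ be the (underived) direct image on $\A^1$ of the local system
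$N$, and put $\sM_r=\sN^{\boxtimes r}$. The vector $e$ gives an inclusion
$\F_p\subseteq\sM_r$. We use induction on $r$, the case $r=0$ being trivial. Let
$g\colon\A^r\to\A^1$ be the last coordinate and put
\[
\Psi_b(V)=H^b_c(\A^{r-1},\Phi(\sM_{r-1}\otimes V)).
\]
The cross effects of $\Psi_b$ are the cohomology groups of those of $\Phi$, so
$\Psi_b$ is small. By induction it vanishes for $b>r-1$. The sheaf
$R^bg_!\Phi(\sM_r)$ has stalks $\Psi_b(\sN_x)$, and on $\A^1\setminus\{0,1\}$ it
is the local system $\Psi_b(N)$. Its $H^2_c$ is therefore $\Psi_b(N)_\Gamma=0$,
and we conclude by the Leray spectral sequence.
\end{proof}

From now on we write $\sM$ for the sheaf $\sM_n$ on $\A^n$.

\begin{lemma}\label{acyclic}
Let $V$ be a finite dimensional $\F_p$-vector space, $k\ge1$, and $\sE$ a torsor
under $K(V\otimes\sM,k)$ on $\A^n$. Then $\Pi=\Pi(\A^n,\sE)$ is $n$-connected.
\end{lemma}

\begin{proof}
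Put $\sJ=V\otimes\sM$. Two local trivialisations of $\sE$ differ by a
translation, which is locally homotopic to the identity since $k\ge1$. So $\sE$
has the same homology sheaves as $K(\sJ,k)$, and for $\Lambda=\Z$ or $\F_p$ there
is a spectral sequence
\[
E^2_{a,b}=H^{2n-a}_c\bigl(\A^n,\mathcal H_b(K(\sJ,k),\Lambda)\bigr)
\implies H_{a+b}(\Pi,\Lambda).
\]
The row $b=0$ is the homology of a point. For $\Lambda=\Z$ the other terms are
finite $p$-groups. For $\Lambda=\F_p$ they vanish when $1\le b\le n$ and $a<n$, by
Lemma~\ref{monodromy}. Together these facts give $\widetilde H_i(\Pi,\Z)=0$ for
$i\le n$.

It remains to show that $\pi_1(\Pi)$ is abelian. If $k\ge2$, then $\sE\to*$ is
$2$-connected and $\Pi$ is simply connected. Let $k=1$, so that $\sE$ is a gerbe,
and choose a point $u$ of $U=(\A^1\setminus\{0,1\})^n$. As $\sE$ is locally
constant on $U$, the image of $\sJ_u=\pi_1(\sE_u)$ in $\pi_1(\Pi(U,\sE))$ is
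normal. Covering spaces of $\Pi$ correspond to locally constant sheaves of sets
on $\sE$. Over a ball $D$ on which $\sE$ has a section, such a sheaf is a set
$\Sigma$ with a homomorphism from $\sJ|_D$ to the constant sheaf $\Aut(\Sigma)$.
Now $D\cap U$ is connected and dense in $D$. Hence a subset of $\Sigma$ that is
stable over $D\cap U$ is stable over $D$, and an action that is trivial over
$D\cap U$ is trivial over $D$. The first statement shows that a connected
covering stays connected over $U$, so $\pi_1(\Pi(U,\sE))\to\pi_1(\Pi)$ is onto.
The second shows that a covering on which $\sJ_u$ acts trivially comes from
$\A^n$, and so is trivial. Therefore $\sJ_u\to\pi_1(\Pi)$ is onto.
\end{proof}

We turn to gerbes. In the next two results gerbes and their sections are taken in
the \'etale topology, and give topological ones by analytification. The first is
the classical approximation of $\B G$.

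\begin{lemma}\label{stiefel}
Let $X$ be affine, $G\to Q$ a surjection of finite groups, $X'\to X$ a $Q$-torsor
and $\sG$ the gerbe $[X'/G]$ over $X$. Let $S$ be an affine variety over $X$,
possibly empty, and $\sigma$ a section of $\sG$ over $S$. Then there are an
$n$-model $(W,\tau)$ of $\sG$ and an $X$-morphism $\varphi\colon S\to W$ with
$\varphi^*\tau\cong\sigma$.
\end{lemma}

\begin{proof}
Let $L$ be a faithful representation of $G$ and $T$ the variety of pairs of linear
maps $L\to\C^h\to L$ whose composite is the identity. It is smooth and affine,
$G$ acts freely on it, and it has the homotopy type of a Stiefel manifold. So it
is $n$-connected for large $h$. Then $W=(X'\times T)/G$ with its tautological
section is an $n$-model. The section $\sigma$ is a $G$-torsor $P\to S$ with an
equivariant $X$-morphism $P\to X'$. As $S$ is affine, $P\times^GL$ is a direct
summand of the trivial bundle of rank $h$ for large $h$. This gives an
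equivariant map $P\to T$, and hence $\varphi$.
\end{proof}

Call a smooth affine scheme over an affine variety $X$ \emph{standard} if it can
be defined in some $\A^M_X$ by $e$ equations whose Jacobian matrix has rank $e$ at
all of its points. Every smooth affine $S\to X$ carries a vector bundle whose
total space is standard. Indeed, the total space of the normal bundle of an
embedding in affine space has trivial relative tangent bundle. In a suitable
embedding its conormal module $I/I^2$ is therefore free. Lift a basis to
$g_1,\dots,g_e\in I$. By Nakayama's lemma $hI\subseteq(g_1,\dots,g_e)$ for some
$h\equiv1\bmod I$, and we add a variable $z$ and the equation $zh=1$. Note that a
vector bundle over an $n$-model is again an $n$-model.

\begin{proposition}\label{gerbes}
Let $X=\Spec R$ be an affine variety and $\sG$ a gerbe on $X$ banded by a
constructible sheaf $\sF$ of abelian groups. Then $\sG$ has an $n$-model, with an
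\'etale section, for every $n$.
\end{proposition}

\begin{proof}
We use Noetherian induction on the closed subschemes of $X$. At a generic point
of $X$ the class of $\sG$ is a class in Galois cohomology, and so is inflated from
a finite quotient. Spreading out, we find $t\in R$ such that $V=\Spec R_t$ is
non-empty and $\sG|_V$ has the form required in Lemma~\ref{stiefel}. Put
$E=\Spec R/t$. By induction $\sG|_E$ has an $n$-model $(S_0,\sigma_0)$, which we
may take to be standard.

We first extend it to $X$. Lift the equations of $S_0$, and a right inverse of
their Jacobian matrix, to polynomials over $R$. Inverting the determinant of the
product of the two matrices we obtain a smooth affine $S\to X$ with $S_E=S_0$. By
Gabber's theorem \cite{Ga}, the cohomology of a torsion sheaf on the
henselisation of $S$ along $S_0$ maps isomorphically to its cohomology on $S_0$.
In degrees $2$ and $1$ this shows that $\sigma_0$ extends to the henselisation.
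After replacing $S$ by an affine \'etale neighbourhood with the same fibre over
$E$, it extends to a section $\sigma$ over $S$. Passing to a vector bundle, we may
assume that $S$ is standard, say
\[
S=\{g(s)=0\}\subseteq\A^M_X,\qquad g=(g_1,\dots,g_e).
\]
The pair $(S,\sigma)$ is an $n$-model over $E$, but we know nothing about its
fibres over $V$.

Lemma~\ref{stiefel} gives an $n$-model $(W,\tau)$ over $V$ and
$\varphi\colon S_V\to W$ with $\varphi^*\tau\cong\sigma$. Passing to a vector
bundle and composing $\varphi$ with the zero section, we may assume that $W$ too
is standard, say
\[
W=\{F(w)=0\}\subseteq\A^{M'}_V,\qquad F=(F_1,\dots,F_c).
\]
Represent $\varphi$ by polynomials in $R_t[s]$. Modulo the ideal $(g)$ we have
$F(\varphi)\equiv0$, and $dF(\varphi)B\equiv1$ for some $M'\times c$ matrix $B$
over $R_t[s]$. Introduce a variable $\lambda$ and tuples of variables $u,a,b$ of
lengths $e,c,M'$, and put
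\[
w=\varphi(s)+\lambda B(s)a+\lambda^2b.
\]
Taylor's formula gives
\begin{equation}\label{taylor}
F(w)\equiv\lambda a+\lambda^2H\pmod{g(s)-\lambda^2u},
\end{equation}
where $H$ is a $c$-tuple of elements of the ideal $(u,a,b)$ of
$R_t[\lambda,s,u,a,b]$. Now set $\lambda=t^l$, with $l\ge1$ so large that
$\lambda H$ is the image of $tH'$ for a tuple $H'$ in the ideal $(u,a,b)$ of
$R[s,u,a,b]$. We define
\[
Y=\Spec R[s,u,a,b]\big/\bigl(g(s)-t^{2l}u,\ a+tH'\bigr).
\]

Over $V$ we may eliminate $u$ and use $w$ as a coordinate in place of $b$. By
(\ref{taylor}) the remaining equations say that $F(w)=0$. Over $E$ the equations
are $g(s)=0$ and $a=0$. Thus
\[
Y_V\cong W\times\A^{M+c},\qquad Y_E\cong S_E\times\A^{e+M'}.
\]
At a point over $E$ the Jacobian matrix of the $e+c$ equations with respect to $s$
and $a$ has rank $e+c$. Hence $Y\to X$ is smooth. Setting $u=a=b=0$ defines an
$X$-morphism $\iota\colon S\to Y$. Over $E$ it is the zero section, and over $V$
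it satisfies $w\circ\iota=\varphi$.

We still have to extend the section $w^*\tau$ from $Y_V$ to $Y$. The obstruction
lies in $H^2_{Y_E}(Y,\sF)$, and if it vanishes the isomorphism classes of
extensions form a torsor under $H^1_{Y_E}(Y,\sF)$. Let $i\colon E\to X$ be the
inclusion. By the smooth base change theorem $H^*_{Y_E}(Y,\sF)$ and
$H^*_{S_E}(S,\sF)$ are the cohomology of $Y_E$ and of $S_E$ with coefficients in
the pullbacks of $Ri^!\sF$. By homotopy invariance
\[
\iota^*\colon H^*_{Y_E}(Y,\sF)\longrightarrow H^*_{S_E}(S,\sF)
\]
is therefore an isomorphism. As $\iota^*w^*\tau\cong\sigma|_{S_V}$ has the
extension $\sigma$, the section $w^*\tau$ has an extension $\rho$ with
$\iota^*\rho\cong\sigma$. Up to homotopy equivalence the map $Y_x\to\sG_x$ given by
$\rho$ is $W_x\to\sG_x$ for $x\in V$ and $S_x\to\sG_x$ for $x\in E$. So $(Y,\rho)$
is an $n$-model.
\end{proof}

\begin{theorem}\label{main}
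Let $X$ be a variety that is quasi-projective or smooth, and let $Z\to X$ be a
fibration with $\pi$-finite fibres. For every $n$ there are an affine variety
$Y$, a smooth morphism $Y\to X$ and a continuous map $Y\to Z$ over $X$ such that
$Y_x\to Z_x$ is $n$-connected for every $x\in X$. The map $Y\to Z$ is then
$n$-connected as well.
\end{theorem}

\begin{proof}
The first assertion says that the sheaf of sections of $Z$ has an $n$-model. The
second follows from it by applying $\Pi(X,-)$. By the Jouanolou--Thomason trick
\cite[\S4]{We} there is a bundle of affine spaces over $X$ with affine total
space, so by (b), with $\sB=*$, we may assume that $X$ is affine.

For an abelian sheaf $\sF$ and $\kappa\in H^{m+1}(X,\sF)$, let $K(\sF,m;\kappa)$
be the sheaf of paths from $0$ to $\kappa$ in $K(\sF,m+1)$. It is a torsor under
$K(\sF,m)$. We claim that $\sE=K(\sF,m;\kappa)$ has an $n$-model whenever $X$ is
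affine, $\sF$ is a constructible $\F_p$-sheaf and $m\ge1$. For $m=1$ this is
Proposition~\ref{gerbes}. Let $m\ge2$ and assume the claim for $m-1$ and all
affine varieties.

An injective \'etale $\F_p$-sheaf containing $\sF$ is the filtered union of its
constructible subsheaves, and \'etale cohomology commutes with filtered colimits.
Hence $\kappa$ dies in some constructible $\sI\supseteq\sF$. Let
$f\colon X\times\A^n\to X$ be the projection. The inclusions $\sF\subseteq\sI$ and
$\F_p\subseteq\sM$ give an exact sequence of constructible sheaves
\[
0\longrightarrow f^*\sF\longrightarrow\sI\boxtimes\sM\longrightarrow\sF'
\longrightarrow0 .
\]
The class $f^*\kappa$ dies in the middle term, so it is the coboundary of some
$\kappa'\in H^m(X\times\A^n,\sF')$. Put $\sE'=K(\sF',m-1;\kappa')$. The connecting
map $K(\sF',m)\to K(f^*\sF,m+1)$ induces a map $\sE'\to f^*\sE$, which is
equivariant for $K(\sF',m-1)\to K(f^*\sF,m)$. Its fibres are therefore torsors
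under $K(\sI\boxtimes\sM,m-1)$. By base change and the projection formula, a
homotopy fibre of $(f_\sharp\sE')_x\to\sE_x$ is obtained by applying
$\Pi(\A^n,-)$ to a torsor under $K(\sI_x\otimes\sM,m-1)$. By Lemma~\ref{acyclic}
the map $f_\sharp\sE'\to\sE$ is thus $n$-connected. As $\sE'$ has an $n$-model by
induction, the claim follows from (a).

Now consider the fibrewise Postnikov tower of $Z$. It is finite, so by (b) it is
enough to treat, over every connected affine variety, a fibre that is a finite
set or a $K(G,m)$ with $G$ finite. The first case is the Riemann existence
theorem \cite[XII, 5.1]{SGA1}. If $G$ is abelian, the sheaf of sections is
$K(\sA,m;\kappa)$ for a local system $\sA$ with stalk $G$. For a prime $p$
dividing $|G|$ it maps to $K(\sA/p\sA,m;\bar\kappa)$ with fibres $K(pG,m)$. So the
claim, (b) and induction on $|G|$ give a model.

Finally let $m=1$ and let $G$ be arbitrary. The fundamental groups of the fibres
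form a local system of groups on $Z$, and so define an $\Aut(G)$-torsor on $Z$.
The associated $\Out(G)$-torsor descends to a covering $X'\to X$, which is
algebraic. We obtain a map from the sheaf of sections of $Z$ to the gerbe
$[X'/\Aut(G)]$. On stalks it is $\B G\to\B(G/C)$, where $C$ is the centre of $G$.
The target has an $n$-model by Lemma~\ref{stiefel}, and the fibre $\B C$ has just
been dealt with. One more use of (b) finishes the proof.
\end{proof}

\begin{remark}
(i) The restriction to a range of degrees is needed even when $X$ is a point,
since $K(\Z/p,m)$ has cohomology in infinitely many degrees for $m\ge1$.

(ii) The homotopy groups cannot simply be allowed to be finitely generated. Let
$X$ be smooth and projective and $Z$ a circle bundle whose Chern class is not of
type $(1,1)$. Then the kernel of $H^2(X,\Q)\to H^2(Z,\Q)$ is not a Hodge
substructure, so there is no $2$-model.

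(iii) One cannot in general take $Y$ projective, as a $\pi$-finite space has no
rational cohomology in degree $2$. We do not know whether $Z\times\C P^\infty$
always has smooth projective approximations when $X$ is smooth and projective.
\end{remark}

\subsection{Bounding the dimension}

The varieties just constructed have very large dimension. If we no longer ask
that the morphism to $X$ be smooth, the dimension can be lowered to the degree of
connectivity. This also lets us drop all conditions on the homotopy groups above
that degree.

\begin{corollary}\label{cut}
Let $X$ be a connected smooth variety, $d\ge1$, and $h\colon Z\to X$ a map from a
connected CW complex. Assume that the homotopy fibre of $h$ has finitely many
components and finite homotopy groups in degrees $\le d$. Then there are a smooth
affine variety $Y$ of dimension $d$ and a $d$-connected map $g\colon Y\to Z$ such
that $hg$ is homotopic to a morphism of varieties.
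\end{corollary}

\begin{proof}
Make $h$ a fibration and let $Z'\to X$ be its $d$th fibrewise Postnikov section.
The theorem gives a smooth affine $Y'$, algebraic over $X$, with a $d$-connected
map to $Z'$. Multiplying by an affine space we may assume that $\dim Y'\ge d$. Let
$Y$ be a general linear section of $Y'$ of dimension $d$. It is smooth, and
$Y\to Y'$ is $d$-connected by the Lefschetz theorem for smooth quasi-projective
varieties \cite[II, 1.2]{GM}. As $Y$ is affine it has the homotopy type of a
complex of dimension $\le d$ \cite[\S7]{Mi}. The map $Z\to Z'$ is
$(d+1)$-connected, so $Y\to Z'$ lifts to the required $g$.
\end{proof}

\section{Applications}

Let us say that a connected CW complex $Z$ is \emph{approximable} if for every
$d\ge1$ it receives a $d$-connected map from a smooth affine variety of dimension
$d$. Corollary~\ref{cut}, with $X$ a point, shows that every connected complex
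with finite homotopy groups is approximable.

To go further we use that the minimal model of a simply connected smooth variety
has positive weights \cite{Mo}. We need only the following consequence
\cite[Thm~B]{Ma} (see also \cite{BMSS}): if two simply connected finite complexes
have the same rational homotopy type, and it has positive weights, then there are
maps between them in both directions that are rational equivalences. We write
$P_d$ for the $d$th Postnikov section.

\begin{theorem}\label{rational}
Let $Z$ be a simply connected CW complex with finite skeleta and let $d\ge2$. The
following are equivalent.

\textup{(i)} $P_dZ$ is homotopy equivalent to $P_dY$ for a smooth affine variety
$Y$.

\textup{(ii)} $P_dZ$ has the rational homotopy type of $P_dX$ for a simply
connected smooth variety $X$.

\noindent When they hold, $Z$ receives a $d$-connected map from a smooth affine
variety of dimension $d$.
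\end{theorem}

\begin{proof}
Clearly (i) implies (ii), so assume (ii). Let $Z'$ be the $(d+1)$-skeleton of $Z$
and $X_\Q$ the rationalisation of $X$. The map $Z'\to P_dX_\Q$ lifts to $X_\Q$, and
the lift is an isomorphism on rational homotopy groups in degrees $\le d$. The
total rational homology of the pair $(X_\Q,Z')$ is finite dimensional, and its
lowest non-zero group is spanned by relative homotopy classes. Attaching cells
along a basis and repeating, we extend $Z'\to X_\Q$ to a rational equivalence
$X'\to X_\Q$ with $X'$ a simply connected finite complex. The result just recalled
gives a rational equivalence $X'\to X$. Its restriction to $Z'$ induces a rational
equivalence $P_dZ=P_dZ'\to P_dX$.

The homotopy fibre of this map is $\pi$-finite. Let $Z''\to X$ be its homotopy
pullback along $X\to P_dX$. Then $Z''\to P_dZ$ is $(d+1)$-connected.
Corollary~\ref{cut} in dimension $d+1$, applied to $Z''\to X$, gives (i). In
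dimension $d$ it gives a $d$-connected map $Y\to P_dZ$, which lifts to $Z$ because
$Y$ has the homotopy type of a complex of dimension $\le d$.
\end{proof}

\begin{corollary}\label{wedge}
Let $Z$ be a simply connected finite complex of dimension $e\ge2$ that has the
rational homotopy type of a simply connected smooth variety. For every $d>e$ there
is a smooth affine variety of dimension $d$ homotopy equivalent to the wedge of $Z$
with finitely many $d$-spheres.
\end{corollary}

\begin{proof}
Let $Y\to Z$ be $d$-connected, with $Y$ smooth and affine of dimension $d$. As
$e<d$ it has a homotopy section, which we regard as an inclusion $Z\subseteq Y$.
The pair $(Y,Z)$ is $(d-1)$-connected, and its only homology group is
$H_d(Y,Z)=H_d(Y)$, which is free. The inclusion is injective on $\pi_{d-1}$, so
$\pi_d(Y)\to\pi_d(Y,Z)=H_d(Y,Z)$ is onto. Spheres representing a basis give a
homology equivalence $Z\vee\bigvee S^d\to Y$ between simply connected spaces.
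\end{proof}

We do not know whether the spheres can always be left out.

To apply Theorem~\ref{rational} to Eilenberg--MacLane spaces we need a rational
model in each degree. We have $\A^q\setminus\{0\}$ in degree $2q-1$ and the
projective spaces in degree $2$. The other even degrees are supplied by the next
result.

\begin{proposition}\label{loops}
For $q\ge3$ and every $d$ there is a simply connected smooth variety $X$ with
$P_dX\simeq P_d\Omega S^{2q-1}$.
\end{proposition}

\begin{proof}
Put $U=\C^q\setminus\{0\}$. For a smooth variety $Y$ and a morphism
$f\colon Y\to U$ let
\[
Y'=\{(y,\xi,v)\in Y\times(\C^q)^*\times U:\ \xi(f(y))=\xi(v)=1\},\qquad
f'(y,\xi,v)=v.
\]
The projection $Y'\to Y$ is a composite of two $\A^{q-1}$-bundles. The morphism
$f'$ is smooth at $(y,\xi,v)$ if $f$ is smooth at $y$. It is also smooth there if
$v\ne f(y)$, for then these vectors are independent and $v$ can be moved freely
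with $y$ fixed. Starting with $Y$ a point and iterating $r$ times, we get a
contractible smooth variety whose morphism to $U$ is smooth outside a closed set
of codimension $r(q-1)$. Removing that set gives a smooth morphism
$f\colon Y\to U$ with $Y$ as highly connected as we like. Its homotopy fibre then
has the $d$-type of $\Omega S^{2q-1}$, and so has that of $f'$.

We show that further iteration makes the fibres approximate the homotopy fibres.
Let $\sL$ be the locally constant sheaf of homotopy fibres of $f$, and $\sR$ the
cone of $C_*(f_\sharp*)\to C_*(\sL)$, with integer coefficients. As $\Pi(U,-)$
turns $f_\sharp*\to\sL$ into an equivalence, we have $R\Gamma_c(U,\sR)=0$. Let $U'$
be the result of our construction for the identity of $U$, with its two
projections $p_1,p_2\colon U'\to U$. Both are bundles with contractible fibres.
Hence $p_{2\sharp}p_1^*$ takes $f_\sharp*\to\sL$ to the corresponding map for $f'$,
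and the cone for $f'$ is $\sR'=Rp_{2!}p_1^*\sR[4q-4]$.

Let $v\in U$ and $\ell=\C^\times v$. Under $p_1$ the fibre $p_2^{-1}(v)$ is the
union of an $\A^{q-2}$-bundle over $U\setminus\ell$ and an $\A^{q-1}$ over $v$. So
there is a distinguished triangle
\[
R\Gamma_c(U\setminus\ell,\sR)[2q]\longrightarrow\sR'_v\longrightarrow
\sR_v[2q-2].
\]
Since $R\Gamma_c(U,\sR)=0$, its first term is $R\Gamma_c(\ell,\sR)[2q-1]$. If $\sR$
lies in cohomological degrees $\le-c$, it follows that $\sR'$ lies in degrees
$\le-c-(2q-3)$. After enough iterations the map from a fibre to the homotopy fibre
is therefore a homology isomorphism in degrees $\le d+1$.

The fibre $Y'_v$ is smooth, and has a dense open subset that is an
$\A^{q-2}$-bundle over $Y\setminus f^{-1}(\ell)$. As $f^{-1}(\ell)$ has codimension
$q-1\ge2$, it follows that $Y'_v$ is simply connected. We conclude by Whitehead's
theorem.
\end{proof}

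\begin{corollary}\label{free}
A simply connected CW complex with finite skeleta whose rational cohomology is a
free graded commutative algebra is approximable. In particular this holds for
$K(A,m)$ with $A$ finitely generated and $m\ge2$, for simply connected $H$-spaces
of finite type, and for the classifying spaces of connected finite loop spaces.
\end{corollary}

\begin{proof}
Each Postnikov section of such a space is rationally a finite product of spaces
$K(\Q,m)$, and $\Omega S^{2q-1}$ is rationally $K(\Q,2q-2)$. So a product of the
varieties above satisfies condition (ii) of Theorem~\ref{rational}. The spaces
listed have free rational cohomology by the theorems of Hopf and Borel.
\end{proof}

For $m=1$ a finitely generated abelian group is dealt with by multiplying by a
torus. Note that a finite loop space need not come from an algebraic group, so
that in general there is no torsor from which its approximations could be built.

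Our last application goes back to the use that Atiyah and Hirzebruch made of their
varieties. They found cohomology classes that have an algebraic multiple but are
not algebraic, for a reason that depends only on a finite part of the homotopy
type. Their obstruction, like its refinement by Totaro \cite{To1}, thus survives
pullback by any sufficiently highly connected morphism. In $K$-theory no
obstruction has this property.

\begin{theorem}\label{Ktheory}
Let $X$ be a connected smooth variety and $\xi\in K^0_{\mathrm{top}}(X)$. Assume
that $N\xi$ is algebraic for some integer $N\ge1$. For every $d\ge1$ there are a
smooth affine variety $Y$ of dimension $d$ and a $d$-connected morphism
$g\colon Y\to X$ such that $g^*\xi$ is algebraic.
\end{theorem}

\begin{proof}
By the Jouanolou--Thomason trick we may assume that $X$ is affine. After adding a
large integer to $\xi$, we may assume that it is the class of a topological bundle
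$E$ of rank $k$ with $2k\ge d+2$, and that $E^{\oplus N}$ is topologically
isomorphic to an algebraic bundle $F$. Let $W\to X$ be the quotient of the frame
bundle of $F$ by the diagonal subgroup $\GL_k\subseteq\GL_{Nk}$. It is a smooth
variety and carries an algebraic bundle $T$ of rank $k$. The isomorphism
$E^{\oplus N}\cong F$ defines a continuous section $s\colon X\to W$ with
$s^*T\cong E$.

For $i<2k$ the map $\pi_i(\GL_k(\C))\to\pi_i(\GL_{Nk}(\C))$ is multiplication by
$N$ on $\Z$ or on $0$. Hence the fibre $\GL_{Nk}/\GL_k$ of $W\to X$ has finite
homotopy groups in degrees $<2k$. The homotopy fibre of $s$ is its loop space, so
Corollary~\ref{cut} applies to $s$. We get a $d$-connected map $h\colon Y\to X$
such that $sh$ is homotopic to a morphism $f\colon Y\to W$. The composite $g$ of
$f$ with $W\to X$ is a morphism homotopic to $h$, and $g^*E$ is topologically
isomorphic to the algebraic bundle $f^*T$.
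\end{proof}

\begin{corollary}
Let $X$ be a smooth projective threefold and $\alpha\in H^4(X,\Z)$ a Hodge class.
For every $d$ there is a $d$-connected morphism $g\colon Y\to X$ from a smooth
affine variety such that $g^*\alpha$ is the class of an algebraic cycle.
\end{corollary}

\begin{proof}
The map $c_2\colon\B\mathrm{SU}\to K(\Z,4)$ is $6$-connected, so $\alpha=c_2(\xi)$
for some $\xi$ with $c_1(\xi)=0$. The rational Hodge conjecture holds for
threefolds, so the Chern character of $\xi$ is the class of a cycle with rational
coefficients. By the Riemann--Roch theorem a non-zero multiple of $\xi$ is then
algebraic. We apply Theorem~\ref{Ktheory} and take the second Chern class.
\end{proof}

\begin{remark}
(i) This applies to Koll\'ar's counterexamples \cite{Ko} to the integral Hodge
conjecture. The morphism $g$ is then necessarily quite different from a bundle of
affine spaces, as those do not change the Chow groups.

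(ii) Theorem~\ref{rational} leaves the rational problem: to decide which simply
connected minimal models belong, in a given range, to smooth varieties. Every
solution of it is now also a solution of the integral problem.
\end{remark}

\end{document}
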